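# Rigid preprojective modules and the dual canonical basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the open orbit conjecture of Geiss, Leclerc and Schröer for every symmetric Kac–Moody algebra: the dual semicanonical basis vector of a rigid preprojective module is dual canonical. The corresponding simple quiver Hecke module is real. We compute its R-matrix degrees and the heads of its products with all simple modules in terms of generic homomorphisms and extensions. For every symmetrizable Kac–Moody algebra we prove a quantum version: a weighted count of composition series of a rigid module over the preprojective algebra of a modulated graph gives a dual canonical basis vector.

## 1. Introduction

Kashiwara and Saito [KS] showed that the irreducible components of Lusztig's nilpotent varieties form the crystal $B(\infty)$, and so label the canonical basis. Nandakumar and Tingley [NT] extended this to symmetrizable types using the preprojective algebras of Dlab and Ringel [DR]. They asked whether modulated graphs also describe semicanonical and canonical bases. Fei [F] recently constructed semicanonical bases in this setting. This paper concerns the canonical basis.

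Let $Q$ be a finite quiver without loops and $\Pi$ its preprojective algebra over $\mathbb C$. All preprojective modules in this paper are finite-dimensional and nilpotent. For a module $X$ and a word $\mathbf i=(i_1,\dots,i_l)$ in the vertices, let $\mathrm{Fl}_{\mathbf i}(X)$ be the variety of composition series $0=F_0\subset\dots\subset F_l=X$ with $F_r/F_{r-1}\cong S_{i_r}$. Put
$$\varphi_X(\mathbf i)=\chi(\mathrm{Fl}_{\mathbf i}(X)).$$
A component $Z$ of a nilpotent variety determines three objects:

- the dual semicanonical vector $\rho_Z=\varphi_X$, for $X$ generic in $Z$ [L2];
- the dual canonical vector $b_Z^*$, viewed as a $\mathbb Z[v^{\pm1}]$-valued function on words;
- the self-dual simple module $L_Z$ with character $b_Z^*$ over the quiver Hecke algebra of $Q$ in characteristic zero [VV].

In general $\rho_Z\neq b_Z^*|_{v=1}$, already in type $A_5$ [GLS1]. The **open orbit conjecture** [GLS3, Conjecture 18.1] predicts equality when $Z$ contains an open orbit. Equivalently, $Z$ is the orbit closure $Z(M)$ of a module $M$ that is *rigid*, meaning $\operatorname{Ext}^1_\Pi(M,M)=0$. Related conjectures on products are due to Geiss–Schröer [GS] and, for $p$-adic $GL_n$, to Lapid–Mínguez [LM2].

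### Previous results

The conjecture is known for modules reachable by cluster mutation from the standard seeds. This follows from [GLS3] and the theorem of Kang, Kashiwara, Kim and Oh [KKKO2] that cluster monomials are dual canonical. That theorem was extended to symmetrizable types by Qin [Q] and McNamara [Mc].

In type $A$, Lapid and Mínguez proved reality and the socle formula for regular rigid components [LM1, LM2], and then for multiplicity-free ones [LM3]. They also found a rigid module of type $A_7$ to which their induction does not apply. The recent preprint [S] obtains the socle formula and the pole orders of intertwining operators for all rigid components of type $A$, using vanishing cycles.

### New results

**Theorem A.** *For every $Q$ and every rigid $\Pi$-module $M$,*
$$\varphi_M=b^*_{Z(M)}\big|_{v=1}.$$
*The simple module $L_M:=L_{Z(M)}$ is real, that is, $L_M\circ L_M$ is simple.*

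For simple quiver Hecke modules $L,S$ of weights $\beta,\gamma$, let $\Lambda(L,S)$ be the degree of the renormalized R-matrix. Put $\widetilde\Lambda(L,S)=\frac12(\Lambda(L,S)+(\beta,\gamma))$, as in [KKKO2]. Write $\hom$ and $\operatorname{ext}^1$ for dimensions, taken generically when an argument is a component. Let $Z_1*Z_2$ be the component of generic extensions with quotient in $Z_1$ and submodule in $Z_2$ [AL].

**Theorem B.** *Let $M$ be rigid and let $Z$ be any component.*

1. *$\widetilde\Lambda(L_M,L_Z)=\hom(M,Z)$ and $\widetilde\Lambda(L_Z,L_M)=\hom(Z,M)$.*
2. *Up to grading shift, the head of $L_Z\circ L_M$ is $L_{Z(M)*Z}$, and the head of $L_M\circ L_Z$ is $L_{Z*Z(M)}$.*
3. *$L_M\circ L_Z$ is simple if and only if $\operatorname{ext}^1(M,Z)=0$.*

For the symmetrizable case, take a modulated quiver over $\mathbb F_q$. It consists of fields $K_i=\mathbb F_{q^{d_i}}$ for $i\in I$ and, for $i\ne j$, $(K_j,K_i)$-bimodules ${}_jB_i$ over $\mathbb F_q$, of $\mathbb F_q$-dimension $m_{ij}\geq 0$. Set $m_{ii}=0$ and
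$$(\alpha_i,\alpha_j)=2d_i\delta_{ij}-m_{ij}-m_{ji}.$$
Every symmetrizable Cartan matrix arises in this way. We use the Dlab–Ringel preprojective algebra for the trace forms (§2.1).

Every rigid module has a $\mathbb Z$-grading in which the original arrows have degree $0$ and the reversed arrows have degree $-1$ (Lemma 2.1). Let $F$ be a graded composition series whose $r$-th factor is $S_{i_r}$ in degree $n_r$. Put
$$e(F)=\sum_{\substack{r<s\\ n_r<n_s}}d_{i_r}\delta_{i_ri_s}+\sum_{\substack{r<s\\ n_r>n_s}}m_{i_si_r},\qquad N_{\mathbf i}=\sum_{r<s}\big(d_{i_r}\delta_{i_ri_s}+m_{i_si_r}\big).$$

**Theorem C.** *Let $M$ be a rigid module over this algebra, with any such grading. There are a canonical basis element $b_M$ and an integer $\kappa$ such that, for every word $\mathbf i$,*
$$b_M^*(\mathbf i)\big|_{v=\sqrt q}=q^{(\kappa-N_{\mathbf i})/2}\sum_F q^{e(F)},$$
*where $F$ runs over the graded composition series of $M$ of type $\mathbf i$. The element $b_M$ is the one with the same string as $M$ (§2.2). If $M\oplus M'$ is rigid, then $b_M^*\circ b_{M'}^*\in v^{\mathbb Z}\,b^*_{M\oplus M'}$.*

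No reachability or finite type hypothesis is needed. For the type $A$ cases of Theorem B and of the reality statement, priority belongs to [LM1–3] and [S], which we do not use. Together with [GLS3], Theorem A gives a new proof that cluster monomials are dual canonical at $v=1$. We do not prove the conjectured converse, that reality implies rigidity.

### Method

We attach to $M$ an exponential integral $\mu$ on Lusztig's perverse sheaves. It is modelled on generalized Whittaker functionals and plays the role of a microlocal stalk (compare [NaT]).

Rigidity permits a "root exchange", in the sense of [GGS], which compares $\mu\otimes\mu$ with the integral for $M\oplus M$. The swap of the two summands of $M\oplus M$ lies in the connected group $GL_2$, so it acts trivially on cohomology. This forces $\mu$ to have total rank at most one. That last step is a sheaf-theoretic analogue of the R-matrix arguments of [KKKO1].

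Theorem B then follows from a refinement of the multiplication formula of [GLS2].

## 2. Preliminaries

### 2.1. Modules

The ground field $K$ is $\mathbb F_q$ or algebraically closed. In the second case all $K_i=K$, and we have an ordinary quiver with $m_{ij}$ arrows $i\to j$. For $V=\bigoplus V_i$, with $V_i$ a $K_i$-vector space, put
$$E=\bigoplus_{i\neq j}\operatorname{Hom}_{K_j}({}_jB_i\otimes_{K_i}V_i,V_j),\qquad \mathfrak g=\bigoplus_i\operatorname{End}_{K_i}(V_i).$$
Composition makes $E$ a $\mathfrak g$-bimodule, and we write $[c,y]=cy-yc$. The group $G=\mathfrak g^\times$ acts by conjugation.

Traces identify the $K$-dual $E^*$ with the space of reversed arrows. A preprojective module structure on $V$ is a pair $M=(x,\xi)\in E\times E^*$ such that
$$\xi([c,x])=0\quad\text{for all }c\in\mathfrak g.\tag{2.1}$$
These are the Dlab–Ringel relations for the trace forms, with signs given by the orientation. We do not consider the deformed forms of [NT, §4.2].

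The space $\operatorname{Ext}^1(M,M)$ consists of the pairs $(y,\eta)$ satisfying $\xi([c,y])+\eta([c,x])=0$ for all $c$, modulo the pairs $([c,x],[c,\xi])$. In particular, rigidity is preserved by field extension.

**Lemma 2.1.** *Let $M=(x,\xi)$ be rigid.*

*(a) If $y\in E$ and $\xi([c,y])=0$ for all $c$ with $[c,x]=0$, then $y\in[\mathfrak g,x]$.*

*(b) $V$ has a grading in which $x$ has degree $0$ and $\xi$ has degree $-1$.*

*Proof.* (a) The functional $c\mapsto\xi([c,y])$ factors through $c\mapsto[c,x]$. It therefore equals $-\eta([c,x])$ for some $\eta\in E^*$. Then $(y,\eta)$ is a cocycle, hence a coboundary.

(b) Over $\overline K$, the orbit of a rigid module is open in the module variety. So it contains $(x,t\xi)$ for almost all $t$. Hence the reduced group
$$\{(g,t)\in G\times\mathbb G_m:\ g\cdot x=x,\ g\cdot\xi=t^{-1}\xi\}$$
surjects onto $\mathbb G_m$. Choose a maximal torus of it defined over $K$. The projection to $\mathbb G_m$ is a nontrivial character $\tau$ of this torus. The map $x$ preserves the weights of $V\otimes\overline K$, and $\xi$ lowers them by $\tau$.

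Choose a Galois-invariant $\mathbb Q$-valued linear form $u$ on the character lattice with $u(\tau)=1$. Place the weight space of $\omega$ in degree $\lfloor u(\omega)\rfloor$. This grading descends to $K$. ∎

Over $\mathbb C$ we will use Crawley-Boevey's formula [CB, Lemma 1]. For modules $M,X$ of dimension vectors $\beta,\gamma$,
$$\operatorname{ext}^1(M,X)=\hom(M,X)+\hom(X,M)-(\beta,\gamma).\tag{2.2}$$

### 2.2. Words and strings

Let $\mathbf B$ be the canonical basis of Lusztig's algebra $\mathbf f$, with generators $\theta_i$. For $b\in\mathbf B$, let $b^*(\mathbf i)$ be the coefficient of $b$ in $\theta_{i_1}\cdots\theta_{i_l}$. It is invariant under $v\mapsto v^{-1}$. Functions on words are multiplied by the quantum shuffle product
$$(f\circ g)(\mathbf i)=\sum_{J\subset\{1,\dots,l\}}v^{-n(J)}f(\mathbf i_J)\,g(\mathbf i_{J^c}),\qquad n(J)=\sum_{r\in J,\ s\notin J,\ s<r}(\alpha_{i_r},\alpha_{i_s}).\tag{2.3}$$
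We write $fg$ for the product at $v=1$. One has $\varphi_{X\oplus X'}=\varphi_X\varphi_{X'}$ [GLS1].

Fix a sequence $j_1,j_2,\dots$ in which every vertex occurs infinitely often. The *string* $\mathbf a(X)=(a_1,a_2,\dots)$ of a module is defined as follows. Divide $X$ by the $S_{j_1}$-isotypic part $S_{j_1}^{a_1}$ of its socle, repeat with $j_2$ for the quotient, and so on. We call the pieces $S_{j_k}^{a_k}$ the *layers* of $X$. The string $\mathbf a(b)$ of $b\in\mathbf B$ is defined likewise by the crystal operators. The Kashiwara–Saito labelling is normalized by $\mathbf a(b_Z)=\mathbf a(X)$ for generic $X\in Z$.

Let $\mathbf i(\mathbf a)$ be the word $j_1^{a_1}j_2^{a_2}\cdots$, and order strings lexicographically. By [L1, Theorem 14.3.2],
$$b^*(\mathbf i(\mathbf a))=0\ \text{ if }\mathbf a>\mathbf a(b),\qquad b^*(\mathbf i(\mathbf a))=\prod_k[a_k]^!_{j_k}\ \text{ if }\mathbf a=\mathbf a(b).\tag{2.4}$$
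Similarly, $X$ has no composition series of type $\mathbf i(\mathbf a)$ if $\mathbf a>\mathbf a(X)$. Those of type $\mathbf i(\mathbf a(X))$ are given by complete flags in the layers. Order the components of a given dimension vector by their strings. Comparing these two triangularity statements gives
$$\rho_Z\in b_Z^*|_{v=1}+\sum_{Z'<Z}\mathbb Z\, b^*_{Z'}|_{v=1}.\tag{2.5}$$

### 2.3. Lusztig's sheaves

Consider an ordinary quiver over $k=\overline{\mathbb F}_q$. We use coefficients $\overline{\mathbb Q}_\ell$, identified with $\mathbb C$.

For a word $\mathbf i$, the variety $\widetilde{\mathcal F}_{\mathbf i}$ of pairs $(y,F)$, with $y\in E$ and $F$ a $y$-stable flag of type $\mathbf i$, is smooth of dimension $N_{\mathbf i}$. Let $\mathcal L_{\mathbf i}$ be the direct image of its constant sheaf under the proper map to $E$. This complex is $G$-equivariant and is a direct sum of shifted simple perverse sheaves. Let $\mathcal P$ be the finite set of simple perverse sheaves that occur for some $\mathbf i$.

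We use three standard facts.

**(L1) Restriction** [L1, §9.2]. Let $V=V'\oplus V''$. Restrict $\mathcal L_{\mathbf i}$ to block upper (or lower) triangular matrices, and take the direct image with compact supports to block diagonal matrices. The result is a direct sum of shifts of the $\mathcal L_{\mathbf i_J}\boxtimes\mathcal L_{\mathbf i_{J^c}}$, one for each $J$ of the appropriate weight. This also holds equivariantly, since the proof by vector bundles and purity applies to finite-dimensional approximations of the Borel construction.

**(L2) Evenness.** The space $\operatorname{Hom}(\mathcal L_{\mathbf i},\mathcal L_{\mathbf i'}[n])$ vanishes for odd $n$. For even $n$, the split Frobenius $\mathrm{Fr}_0$ acts on it by $q^{n/2}$.

Indeed, this space is $H^{BM}_{2N_{\mathbf i'}-n}(\widetilde{\mathcal F}_{\mathbf i}\times_E\widetilde{\mathcal F}_{\mathbf i'})(-N_{\mathbf i'})$. Relative position stratifies the fibre product by iterated affine-space bundles over flag varieties (see [VV]).

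**(L3) Folding** [L1, Chapters 12–14]. Let $\sigma$ be an automorphism of the quiver, possibly trivial, such that no arrow joins two vertices of one orbit. Let it act on $V$ by identifying the spaces along each orbit.

For a word $\mathbf i$ in the set of orbits, define $\mathcal L_{\mathbf i}$ using flags whose $r$-th step adds one dimension at each vertex of the orbit $i_r$. This is one of the complexes above, and it is $\sigma$-equivariant. Put $W^j_{\mathbf i}(P)=\operatorname{Hom}(P,{}^pH^j\mathcal L_{\mathbf i})$ and $N_{\mathbf i}=\dim\widetilde{\mathcal F}_{\mathbf i}$.

If $P\in\mathcal P$ is $\sigma$-stable, there are an isomorphism $\sigma^*P\cong P$ and a canonical basis element $b$ for the folded Cartan datum such that
$$\sum_j\operatorname{tr}\big(\sigma\mid W^j_{\mathbf i}(P)\big)\,v^{\,j-N_{\mathbf i}}=b^*(\mathbf i)\quad\text{for all }\mathbf i.$$

## 3. A multiplicity one theorem

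Let $M=(x,\xi)$ be a rigid module for an ordinary quiver over $k$, graded as in Lemma 2.1. Then $E$ and $\mathfrak g$ are graded, $x\in E_0$, and the functional $\xi$ vanishes on $E_n$ for $n\neq1$.

Let $\mathcal A_\psi$ be the Artin–Schreier sheaf on $\mathbb A^1$ attached to a nontrivial character $\psi$ of $\mathbb F_q$. For a complex $P$ on $E$, define
$$A=x+E_{\ge1},\qquad \mu(P)=H_c^*\big(A,\ P\otimes\xi^*\mathcal A_\psi\big).$$

**Theorem 3.1.** $\displaystyle\sum_{P\in\mathcal P}\dim\mu(P)\le1$.

### 3.1. The doubled space

Let $Y$ be the representation space of $V\oplus V$. Its points are $2\times2$ matrices $y=(y_{ab})$ with entries in $E$. Let $\mathcal L$ be the direct sum of all the complexes $\mathcal L_{\mathbf i}$ on $Y$.

The group $GL_2$ acts on $V\oplus V$, hence on $Y$, and it preserves the function
$$f(y)=\xi(y_{11})+\xi(y_{22}).$$
Let $T=\{\operatorname{diag}(t,t^{-1})\}$, let $w\in GL_2$ be the swap, and write $H_T^*(\mathrm{pt})=\overline{\mathbb Q}_\ell[z]$. For a closed $T$-stable subvariety $X\subset Y$, put
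$$H(X)=H_T^*\big(\mathrm{pt},\,R\Gamma_c(X,\mathcal L\otimes f^*\mathcal A_\psi)\big).$$

Regard $A\times A$ as a set of diagonal matrices, and let $\mathcal H=H(A\times A)[z^{-1}]$. The swap acts on $\mathcal H$ as an involution, with $w(zu)=-z\,w(u)$. If $X\supset A\times A$, let $\overline H(X)\subset\mathcal H$ be the image of the restriction map.

For integers $r,s$, put
$$A(r,s)=\{y:\ y_{11},y_{22}\in A,\ \ y_{12}\in E_{\ge r},\ \ y_{21}\in E_{\ge s}\}.$$
The space $A(1,1)$ is stable under $GL_2$. For $r\ll0$, the space $A(r,2-r)$ equals
$$A^+=\{y:\ y_{11},y_{22}\in A,\ \ y_{21}=0\}.$$

**Lemma 3.2 (root exchange).** *Let $r+s=2$, and let $X$ be $A(r+1,s)$ or $A(r,s+1)$. The image of the restriction map $H(A(r,s))\to H(X)$ is $z^nH(X)$ for some $n\geq0$.*

*Proof.* By symmetry we may take $X=A(r+1,s)$. Let $\pi:A(r,s)\to E_r$ send $y$ to the degree $r$ part of $y_{12}$. Then $X=\pi^{-1}(0)$. Put $X'=\pi^{-1}([\mathfrak g_r,x])$.

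*Step 1: restriction from $A(r,s)$ to $X'$ is an isomorphism.* Let $e\in E_r\setminus[\mathfrak g_r,x]$. The centralizer of $x$ is graded. So Lemma 2.1(a) gives $c\in\mathfrak g_{1-r}$ with $[c,x]=0$ and $\xi([c,e])=1$. Conjugation by $\begin{pmatrix}1&0\\ tc&1\end{pmatrix}$ sends $y$ to
$$\begin{pmatrix}y_{11}-ty_{12}c&y_{12}\\ y_{21}+t(cy_{11}-y_{22}c)-t^2cy_{12}c&\ y_{22}+tcy_{12}\end{pmatrix}.$$

The changes on the diagonal have degree at least $1$. The changes in the lower corner have degree at least $2-r=s$, because $[c,x]=0$. So we have an action of $\mathbb G_a$ on $\pi^{-1}(e)$, and it satisfies $f(t\cdot y)=f(y)+t$.

Hence $\pi^{-1}(e)\cong\mathbb A^1\times(\pi^{-1}(e)\cap f^{-1}(0))$, with $f$ the first projection. By equivariance, $\mathcal L$ is pulled back from the second factor. Since $H_c^*(\mathbb A^1,\mathcal A_\psi)=0$, the cohomology with compact supports of this fibre vanishes. By base change, so does that of $A(r,s)\setminus X'$. This proves Step 1.

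*Step 2: restriction from $X'$ to $X$.* Let $C$ be a complement in $\mathfrak g_r$ to the centralizer of $x$. For $c\in C$, conjugation by $\begin{pmatrix}1&c\\0&1\end{pmatrix}$ sends $y$ to
$$\begin{pmatrix}y_{11}+cy_{21}&\ y_{12}+cy_{22}-y_{11}c-cy_{21}c\\ y_{21}&y_{22}-y_{21}c\end{pmatrix}.$$
This preserves $A(r,s)$ and adds $[c,x]$ to $\pi(y)$. It preserves $f$, because the diagonal changes have degree at least $2$.

We obtain a $T$-equivariant isomorphism $C\times X\cong X'$, where $T$ acts on $C$ with weight $2$. Under it, our equivariant complex is pulled back from $X$. So $H(X')$ is a shift of $H(X)$, and restriction to the zero section is multiplication by the Euler class $(\pm2z)^{\dim C}$. ∎

**Corollary 3.3.** *The involution $w$ preserves $\overline H(A^+)$, and acts on $\overline H(A^+)/z\overline H(A^+)$ by a scalar $\pm1$.*

*Proof.* By the Gysin sequence, $H(A(1,1))/zH(A(1,1))$ embeds $w$-equivariantly in the nonequivariant cohomology $H_c^*(A(1,1),\mathcal L\otimes f^*\mathcal A_\psi)$. The connected group $GL_2$ acts trivially on the latter. So $w$ preserves $\overline H(A(1,1))$ and is the identity on it modulo $z$.

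Apply Lemma 3.2 along the chain
$$A(1,1)\supset A(1,2)\subset A(0,2)\supset A(0,3)\subset A(-1,3)\supset\cdots.$$
It gives $\overline H(A^+)=z^n\overline H(A(1,1))$ for some $n\in\mathbb Z$. The scalar is $(-1)^n$. ∎

### 3.2. Proof of Theorem 3.1

Assume that some $\mu(P)$ is nonzero. Choose $P_0\in\mathcal P$ and a line $U(P_0)\subset\mu^\delta(P_0)$, with the cohomological degree $\delta$ as large as possible among all members of $\mathcal P$. Put $U(P)=0$ for $P\ne P_0$.

Every morphism $P\to P'[n]$ between members of $\mathcal P$ maps $U(P)$ into $U(P')$. Indeed, for $n<0$ the morphism is zero, for $n=0$ Schur's lemma applies, and for $n>0$ it kills $U(P)$ by maximality of $\delta$.

Let $Y^0=E\times E$ be the diagonal matrices, on which $T$ acts trivially. For a $T$-equivariant complex $\mathcal C$ on $Y^0$, put
$$\nu(\mathcal C)=H_T^*\big(\mathrm{pt},R\Gamma_c(A\times A,\mathcal C\otimes f^*\mathcal A_\psi)\big).$$
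Call $\mathcal C$ *split* if it is a direct sum of shifts of sheaves $P\boxtimes P'$, with $P,P'\in\mathcal P$ and with trivial equivariant structure. In that case, omitting shifts,
$$\nu(\mathcal C)=\bigoplus\mu(P)\otimes\mu(P')[z].$$
This free module has the direct summands
$$\nu_1(\mathcal C)=\bigoplus U(P)\otimes\mu(P')[z],\qquad \nu_2(\mathcal C)=\bigoplus\mu(P)\otimes U(P')[z].$$
The Künneth formula gives
$$\operatorname{Hom}_T^*(P_1\boxtimes P_1',P_2\boxtimes P_2')=\operatorname{Hom}^*(P_1,P_2)\otimes\operatorname{Hom}^*(P_1',P_2')[z].$$
Therefore all morphisms between split complexes preserve $\nu_1$ and $\nu_2$. In particular, these submodules do not depend on the chosen decomposition.

Let $Y^+$ and $Y^-$ be the upper and lower triangular matrices, with projections $p^\pm:Y^\pm\to Y^0$. Put $\mathcal C^\pm=p^\pm_!(\mathcal L|_{Y^\pm})$ and $\mathcal C^0=\mathcal L|_{Y^0}$. By (L1), the complexes $\mathcal C^\pm$ are split, and every $P\boxtimes P'$ occurs in $\mathcal C^+$.

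Restriction to the zero section gives morphisms $\epsilon^\pm:\mathcal C^\pm\to\mathcal C^0$. Let $N=\dim E$. The Euler class of $Y^\pm\to Y^0$ is a nonzero multiple of $z^N$, so $z^N=0$ in $H_T^*(Y^\pm\setminus Y^0)$. The cones of $\epsilon^\pm$ are shifted direct images from $Y^\pm\setminus Y^0$, so $z^N$ annihilates them. This has two consequences.

- The module $\nu(\mathcal C^+)=H(A^+)$ is free, so $\epsilon^+$ identifies it with $\overline H(A^+)$. Let $\mathcal U_1,\mathcal U_2\subset\overline H(A^+)$ be the images of $\nu_1(\mathcal C^+)$ and $\nu_2(\mathcal C^+)$.
- The morphism $z^N\epsilon^+$ factors as $\epsilon^-\circ R$ for some $R:\mathcal C^+\to\mathcal C^-[2N]$.

The swap exchanges $Y^+$ with $Y^-$, and exchanges the two factors of $Y^0$. Hence $\epsilon^-\nu_1(\mathcal C^-)=w\,\mathcal U_2$ in $\mathcal H$. Since $R$ preserves $\nu_1$, we obtain
$$z^N\mathcal U_1\subset w\,\mathcal U_2.$$

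Let $u\in\mathcal U_1$. Then $z^Nw(u)\in\mathcal U_2$, and $w(u)\in\overline H(A^+)$ by Corollary 3.3. Since $\mathcal U_2$ is a direct summand of this free module, $w(u)\in\mathcal U_2$. Corollary 3.3 also gives $u\equiv\pm w(u)$ modulo $z\overline H(A^+)$. Thus
$$\mathcal U_1\subset\mathcal U_2+z\overline H(A^+).$$

On the summand $P_0\boxtimes P'$, this says that
$$U(P_0)\otimes\mu(P')\subset\mu(P_0)\otimes U(P').$$
So $\mu(P')=U(P')$ for every $P'\in\mathcal P$, and the total dimension is one. ∎

## 4. Proofs of Theorems C and A

Let $M=(x,\xi)$ be a graded rigid module for a modulated quiver over $\mathbb F_q$. Write $C(\mathbf i)=\sum_Fq^{e(F)}$ for the sum in Theorem C. As before, $A=x+E_{\geq1}$.

**Lemma 4.1.** *We have $C(\mathbf i)=\sum_{(y,F)}\psi(\xi(y))$, where $y$ runs over $A$ and $F$ runs over all $y$-stable flags of type $\mathbf i$ in $V$.*

*Proof.* The group $1+\mathfrak g_{\ge1}$ preserves $A$. It changes the degree one part of $y\in A$ by an element of $[\mathfrak g_1,x]$. By (2.1), it preserves $\xi|_A$.

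By the Bruhat decomposition, each of its orbits on flags contains exactly one graded flag $F$. If the factors of $F$ have degrees $n_r$, the orbit has $q^{e_1}$ elements, where $e_1$ is the first sum in the definition of $e(F)$.

For graded $F$, the subspace $E_F\subset E$ of maps preserving $F$ is graded. So $A\cap E_F$ is empty unless $x$ preserves $F$. In that case it is $x+(E_F)_{\ge1}$, whose dimension $e_2$ is the second sum in $e(F)$.

The sum of $\psi\circ\xi$ over this affine space is $q^{e_2}$ if $\xi$ annihilates $E_F$, and is zero otherwise. Finally, $\xi$ annihilates $E_F$ exactly when the reversed arrows preserve $F$. ∎

### Proof of Theorem C

Extend scalars to $k$. Each $K_i\otimes k$ is a product of $d_i$ copies of $k$. Each simple bimodule is a finite field and splits in the same way. We obtain an ordinary quiver with an automorphism $\sigma$ as in (L3), whose folded Cartan datum is the given one. The Frobenius of our $\mathbb F_q$-structure is $\mathrm{Fr}=\sigma\,\mathrm{Fr}_0$.

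By Lemma 4.1 and the Grothendieck trace formula, $C(\mathbf i)$ is the alternating trace of $\mathrm{Fr}$ on $\mu(\mathcal L_{\mathbf i})$. Since $M$ is nilpotent, it has a graded composition series, so some $C(\mathbf i)$ is nonzero. By Theorem 3.1, exactly one $P\in\mathcal P$ has $\mu(P)\ne0$, and $\dim\mu(P)=1$.

As $A$ and $\xi$ are defined over $\mathbb F_q$, uniqueness gives $\mathrm{Fr}^*P\cong P$. By (L2), $\mathrm{Fr}_0$ acts trivially on $\operatorname{End}(\mathcal L_{\mathbf i})$. It therefore fixes the isotypic projectors of each ${}^pH^j\mathcal L_{\mathbf i}$. So $\mathrm{Fr}_0^*P\cong P$, and hence $\sigma^*P\cong P$.

Choose the last isomorphism and $b\in\mathbf B$ as in (L3), and write $W^j_{\mathbf i}=W^j_{\mathbf i}(P)$. Since $\mu$ kills the other simple constituents,
$$C(\mathbf i)=c_1\sum_j(-1)^j\operatorname{tr}(\sigma\,\mathrm{Fr}_0\mid W^j_{\mathbf i}),\tag{4.1}$$
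with $c_1\ne0$ independent of $\mathbf i$.

By the decomposition theorem, the $\mathrm{Fr}_0$-equivariant map
$$\operatorname{Hom}(\mathcal L_{\mathbf i},\mathcal L_{\mathbf i'}[j'-j])\longrightarrow\operatorname{Hom}(W^j_{\mathbf i},W^{j'}_{\mathbf i'})$$
is surjective. By (L2), all $j$ for which some $W^j_{\mathbf i}$ is nonzero have the same parity. Also $\mathrm{Fr}_0\,g=q^{(j'-j)/2}g\,\mathrm{Fr}_0$ for every linear map $g:W^j_{\mathbf i}\to W^{j'}_{\mathbf i'}$.

Hence $\mathrm{Fr}_0$ acts on $W^j_{\mathbf i}$ by the scalar $c_2q^{j/2}$, with $c_2$ independent of $\mathbf i$ and $j$. Now (4.1) and (L3) give
$$C(\mathbf i)=c_3\,q^{N_{\mathbf i}/2}\,b^*(\mathbf i)|_{v=\sqrt q}\tag{4.2}$$
for a constant $c_3\neq 0$.

*The label and the constant.* We have $C(\mathbf i(\mathbf a))=0$ for $\mathbf a>\mathbf a(M)$. For $\mathbf a=\mathbf a(M)$, the sum runs over graded complete flags in the layers of $M$, which are graded.

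Pairs of positions in different layers contribute a constant to $e(F)$. Within one layer, the weighted sum counts all complete flags, by the orbit count in Lemma 4.1. So $C(\mathbf i(\mathbf a))$ is a power of $\sqrt q$ times $\prod_k[a_k]^!_{j_k}$, evaluated at $v=\sqrt q$.

Comparing with (2.4) gives $\mathbf a(b)=\mathbf a(M)$ and $c_3=q^{-\kappa/2}$ for an integer $\kappa$. This integer depends only on the numbers $d_i,m_{ij}$ and the graded dimensions of the layers. The formula of Theorem C follows, with $b_M=b$.

*Products.* Suppose that $M\oplus M'$ is rigid. Shift the grading of $M'$ so that all its degrees exceed those of $M$. The graded composition series of $M\oplus M'$ are then the shuffles of those of $M$ and $M'$.

Consider a letter $i$ from $M$ and a letter $j$ from $M'$. Their contribution to $2e(F)-N_{\mathbf i}$ is $d_i\delta_{ij}-m_{ji}$ if $i$ comes first, and $m_{ij}-d_i\delta_{ij}$ if $j$ comes first. The second minus the first is $-(\alpha_i,\alpha_j)$, as in (2.3). Therefore
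$$b_M^*\circ b_{M'}^*=v^c\,b^*_{M\oplus M'}\quad\text{at }v=\sqrt q,$$
for an integer $c$ determined by the same numerical data.

Extend scalars to $\mathbb F_{q^n}$, with $n\equiv1$ modulo the order of $\sigma$. This changes neither the three basis elements nor $c$. So the identity holds at infinitely many values of $v$, and hence identically. ∎

### Proof of Theorem A

Grade the complex module $M$ by Lemma 2.1. The grading gives an action of $\mathbb C^\times$ on $\mathrm{Fl}_{\mathbf i}(M)$. Its fixed locus is the disjoint union of the projective varieties $\mathrm{Fl}_{\mathbf i,\mathbf n}$ of graded composition series with degree sequence $\mathbf n$. Thus
$$\varphi_M(\mathbf i)=\sum_{\mathbf n}\chi(\mathrm{Fl}_{\mathbf i,\mathbf n}).$$

The graded module $M$ is defined over a finitely generated subring of $\mathbb C$. After localizing this ring, every fibre is rigid and nilpotent, and the $\ell$-adic Euler characteristics of the finitely many $\mathrm{Fl}_{\mathbf i,\mathbf n}$ are the same in all fibres.

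Reduce modulo a maximal ideal, with residue field $\mathbb F_q$. Applying Theorem C over every $\mathbb F_{q^n}$ gives
$$\sum_{\mathbf n}q^{n\,e(\mathbf i,\mathbf n)}\,\#\mathrm{Fl}_{\mathbf i,\mathbf n}(\mathbb F_{q^n})=q^{n(N_{\mathbf i}-\kappa)/2}\,b^*(\mathbf i)|_{v=q^{n/2}},$$
with $b$ and $\kappa$ independent of $n$.

By the trace formula, both sides are finite linear combinations of sequences $n\mapsto\zeta^n$ with $\zeta\neq0$. Such sequences are linearly independent, so the sums of the coefficients on the two sides agree. This says that $\varphi_M(\mathbf i)=b^*(\mathbf i)|_{v=1}$. Since $\varphi_M=\rho_{Z(M)}$, formula (2.5) gives $b=b_{Z(M)}$.

The module $M\oplus M$ is also rigid. So the ungraded character $\varphi_M^2=\varphi_{M\oplus M}$ of $L_M\circ L_M$ is that of a simple module. These characters are linearly independent, so $L_M\circ L_M$ is simple. ∎

## 5. A one-sided multiplication formula

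From now on we work over $\mathbb C$. For scalar-valued functions on words, put $f\triangleright g=-\frac{d}{dv}(f\circ g)|_{v=1}$. Explicitly,
$$(f\triangleright g)(\mathbf i)=\sum_Jn(J)\,f(\mathbf i_J)\,g(\mathbf i_{J^c}).$$
The operator $f\triangleright(-)$ is a derivation of the shuffle product. If $f$ has weight $\beta$, then $f\triangleright f=\frac12(\beta,\beta)f^2$, because $n(J)+n(J^c)=(\beta,\beta)$.

**Proposition 5.1.** *Let $M$ and $X$ be arbitrary modules. For $\eta\in\operatorname{Ext}^1(M,X)$, let $Y_\eta$ be the middle term of the extension. Then*
$$\varphi_M\triangleright\varphi_X=\hom(M,X)\,\varphi_M\varphi_X-\int_{\mathbb P\operatorname{Ext}^1(M,X)}\varphi_{Y_\eta}\,d\chi .$$

Adding the formulas for $(M,X)$ and $(X,M)$ recovers the formula of [GLS2].

*Proof.* Consider the standard complex $C(M,X)$, in degrees $0,1,2$:
$$\bigoplus_i\operatorname{Hom}(M_i,X_i)\to\bigoplus_{i\to j}\operatorname{Hom}(M_i,X_j)\to\bigoplus_i\operatorname{Hom}(M_i,X_i).$$
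The middle sum is over the arrows of the doubled quiver. Its $H^0$ is $\operatorname{Hom}(M,X)$ and its $H^1$ is $\operatorname{Ext}^1(M,X)$. The trace pairing makes it dual to $C(X,M)$, with degree $n$ paired with degree $2-n$ [CB, GLS2].

Fix a word $\mathbf i$ of length $l$, and put
$$\mathcal B=\coprod_J\mathrm{Fl}_{\mathbf i_J}(M)\times\mathrm{Fl}_{\mathbf i_{J^c}}(X).$$
For $(F,F')\in\mathcal B$, index both flags by $0,\dots,l$, so that $F$ jumps at $J$ and $F'$ jumps at $J^c$. Let $C_\le(M,X)$ be the subcomplex of maps sending $F_r$ into $F'_r$ for all $r$, and let $\overline C(M,X)$ be the quotient complex.

Counting matrix entries shows that $C_\le(M,X)$ has Euler characteristic $n(J)$. Since the jumps are disjoint, its annihilator is $C_\le(X,M)$. Put
$$t=\dim H^0\overline C(M,X),\qquad t'=\dim H^0\overline C(X,M)=\dim H^2C_\le(M,X).$$
Let $\mathcal E$ be the image of $H^1C_\le(M,X)$ in $\operatorname{Ext}^1(M,X)$. The exact sequence
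$$0\to H^0C_\le\to\operatorname{Hom}(M,X)\to H^0\overline C\to H^1C_\le\to\mathcal E\to0$$
gives
$$\dim\mathcal E=\hom(M,X)-n(J)+t'-t.\tag{5.1}$$

Represent $\eta$ by a cocycle, so that $Y_\eta=X\oplus M$ as a vector space. The vertex-graded flags inducing $(F,F')$ are the flags $F'_r+\operatorname{graph}(g|_{F_r})$, for a unique $g\in\overline C^0(M,X)$. Such a flag consists of submodules exactly when $\eta+dg\in C^1_\le$.

So the composition series of $Y_\eta$ lying over $(F,F')$ form an affine space of dimension $t$ if $\eta\in\mathcal E$. There are none otherwise. Since $\chi(\mathbb P\mathcal E)=\dim\mathcal E$, it follows that
$$\int_{\mathbb P\operatorname{Ext}^1(M,X)}\varphi_{Y_\eta}(\mathbf i)\,d\chi=\int_{\mathcal B}\dim\mathcal E\,d\chi.$$
By (5.1), it remains to show that $\int_{\mathcal B}(t-t')\,d\chi=0$.

Partition $\mathcal B$ into locally closed sets $\mathcal B_a$ on which $t$ and $t'$ have constant values $t_a,t'_a$. The case $\eta=0$ partitions $\mathrm{Fl}_{\mathbf i}(X\oplus M)$ into vector bundles of rank $t_a$ over the $\mathcal B_a$. Exchanging $M$ and $X$ partitions the same variety into vector bundles of rank $t'_a$.

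Let $p_a(u)$ be the virtual Poincaré polynomial of $\mathcal B_a$, normalized by $p_a(1)=\chi(\mathcal B_a)$. Then $\sum_ap_a(u)(u^{2t_a}-u^{2t'_a})=0$. Differentiating at $u=1$ gives the required identity. ∎

## 6. Proof of Theorem B

Let $M$ be rigid of dimension vector $\beta$. Put
$$L=L_M,\qquad\varphi=\varphi_M,\qquad h=\tfrac12(\beta,\beta)=\dim\operatorname{End}(M).$$
Write $[S]$ for the ungraded character of a quiver Hecke module $S$. By Theorem A, $L$ is real and $[L]=\varphi$.

Let $\mathcal R$ be the $\mathbb Q$-span of the characters of the simple modules. It is a subring of the shuffle algebra, hence a domain. It contains every $\varphi_X$, and the $\rho_Z$ form a basis of it [L2].

We compare the two bases of $\mathcal R$ through the derivation
$$Dg=\varphi^{-1}(\varphi\triangleright g),\qquad D\varphi=h\varphi .$$
Formula (6.2) below shows that $D$ extends to a derivation of $\mathcal R[\varphi^{-1}]$.

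### 6.1. The dual canonical basis

We use the following results of Kang, Kashiwara, Kim and Oh. They hold for a real self-dual simple module $L$ and any self-dual simple module $S$.

- $S\circ L$ has a simple head $S\nabla L$. The map $S\mapsto S\nabla L$ is injective on simple modules up to shift [KKKO1].
- $v^{\widetilde\Lambda(S,L)}S\nabla L$ is self-dual [KKKO2, Lemma 3.1.4].
- $S\nabla L$ occurs once in $S\circ L$, and $\Lambda(S\nabla L,L)=\Lambda(S,L)$. Every other composition factor $S'$ has $\Lambda(S',L)<\Lambda(S,L)$ [KKKO2, Theorem 4.1.1].
- $L\circ S$ is simple if and only if $\Lambda(L,S)+\Lambda(S,L)=0$ [KKKO2, §3.2].

The same statements hold with the order of the factors reversed.

For $S$ of weight $\gamma$, put
$$\lambda(S)=(\beta,\gamma)-\widetilde\Lambda(S,L)=\tfrac12\big((\beta,\gamma)-\Lambda(S,L)\big).$$
By (2.3), the graded character of $L\circ S$ is obtained from that of $S\circ L$ by replacing $v$ with $v^{-1}$ and multiplying by $v^{-(\beta,\gamma)}$. So it contains the self-dual shift of $S\nabla L$ with coefficient $v^{-\lambda(S)}$.

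Now evaluate and differentiate at $v=1$. Characters of self-dual modules have derivative zero there, so
$$\varphi\,[S]=[S\nabla L]+\cdots,\tag{6.1}$$
$$\varphi\triangleright[S]=\lambda(S)\,[S\nabla L]+\cdots.\tag{6.2}$$
Here $\lambda(S\nabla L)=\lambda(S)+h$, and the omitted terms involve only simples $S'$ with $\lambda(S')>\lambda(S)+h$.

Define the *order* of a nonzero element of $\mathcal R$ by
$$\operatorname{ord}\Big(\sum c_S[S]\Big)=\min\{\lambda(S):c_S\ne0\},$$
and put $\operatorname{ord}0=\infty$. By (6.1) and injectivity, $\operatorname{ord}(\varphi g)=\operatorname{ord}(g)+h$. So the order extends to $\mathcal R[\varphi^{-1}]$. By (6.1), (6.2) and $D\varphi=h\varphi$,
$$\operatorname{ord}(g)=c\quad\Longrightarrow\quad\operatorname{ord}(Dg-cg)>c.\tag{6.3}$$
In particular, a nonzero eigenvector of $D$ has order equal to its eigenvalue.

### 6.2. The dual semicanonical basis

For a module $X$ of dimension vector $\gamma$, put
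$$\lambda(X)=\hom(M,X)-\operatorname{ext}^1(M,X)=(\beta,\gamma)-\hom(X,M).$$
Apply $\operatorname{Hom}(M,-)$ to an extension $0\to X\to Y\to M\to0$. Since $M$ is rigid, we get $\lambda(Y)=\lambda(X)+h$. We also get $\operatorname{ext}^1(M,Y)\le\operatorname{ext}^1(M,X)$, with strict inequality if the extension is not split.

**Lemma 6.1.** *We have $\operatorname{ord}\varphi_X=\lambda(X)$. For every extension $0\to X\to Y\to M\to0$,*
$$\operatorname{ord}(\varphi_Y-\varphi\varphi_X)>\lambda(X)+h.$$

*Proof.* Choose an extension $0\to X\to\widetilde X\to M^n\to0$ with $\operatorname{Ext}^1(M,\widetilde X)=0$, for example a universal one. Put $u_X=\varphi^{-n}\varphi_{\widetilde X}$.

Given a second choice, the pushout over $X$ is isomorphic both to $\widetilde X\oplus M^{n'}$ and to $\widetilde X'\oplus M^n$. So $u_X$ does not depend on the choice. Since $M$ is rigid, a choice for $Y$ is also a choice for $X$, with $n$ increased by one. Hence $u_Y=\varphi u_X$.

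Proposition 5.1, applied to $\widetilde X$, gives $Du_X=\lambda(X)u_X$. So $\operatorname{ord}u_X=\lambda(X)$. Both assertions will therefore follow from
$$\operatorname{ord}(\varphi_X-u_X)>\lambda(X).$$

We prove this by induction on $e=\operatorname{ext}^1(M,X)$. If $e=0$, then $u_X=\varphi_X$. Let $e>0$, and put $t=\hom(M,X)=\lambda(X)+e$. Use Proposition 5.1, the induction hypothesis and $\chi(\mathbb P^{e-1})=e$. Modulo elements of order greater than $\lambda(X)$, they give
$$(D-t)\varphi_X=-\varphi^{-1}\int\varphi_{Y_\eta}\,d\chi\equiv-e\,u_X=(D-t)u_X.$$
By (6.3), $D-t$ preserves the order of any element of order less than $t$. Since $\lambda(X)<t$, the difference $\varphi_X-u_X$ has order greater than $\lambda(X)$. ∎

For a component $Z$, let $\lambda(Z)$ be the generic value of $\lambda(X)$, and put $\tau Z=Z(M)*Z$. By [AL, Theorem 3.1], a generic extension of $M$ by a generic $X\in Z$ is a generic point of the component $\tau Z$. The map $\tau$ is injective [AL, Proposition 5.1]: one recovers $Z$ from the kernel of a generic surjection onto $M$.

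Thus $\lambda(\tau Z)=\lambda(Z)+h$, and Lemma 6.1 gives
$$\operatorname{ord}(\rho_{\tau Z}-\varphi\rho_Z)>\lambda(Z)+h.\tag{6.4}$$
For large $n$ we have $\operatorname{ext}^1(M,\tau^nZ)=0$. By Proposition 5.1, $\rho_{\tau^nZ}$ is then an eigenvector of $D$ with eigenvalue $\lambda(Z)+nh$.

**Lemma 6.2.** $\operatorname{ord}\big(\sum c_Z\rho_Z\big)=\min\{\lambda(Z):c_Z\ne0\}$.

*Proof.* It suffices to treat a nonzero sum $g$ in which all $\lambda(Z)$ have the same value $c$. By (6.4), $\varphi^ng$ is congruent to $\sum c_Z\rho_{\tau^nZ}$ modulo elements of order greater than $c+nh$. The latter sum is nonzero because $\tau$ is injective. For large $n$ it is an eigenvector with eigenvalue $c+nh$, so it has that order. Hence $\operatorname{ord}g=c$. ∎

### 6.3. Comparison

By (2.5), $[L_Z]$ occurs in the expansion of $\rho_Z$. So $\lambda(L_Z)\ge\lambda(Z)$. The inverse transition matrix is also unitriangular, so $\rho_Z$ occurs in the expansion of $[L_Z]$. Lemma 6.2 then gives the opposite inequality. Therefore $\lambda(L_Z)=\lambda(Z)$, which means
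$$\widetilde\Lambda(L_Z,L)=\hom(Z,M).$$

Define $\tau'Z$ by $L_{\tau'Z}\cong L_Z\nabla L$, up to shift. We show that $\tau'Z=\tau Z$, by induction along the total order on the components of a given dimension vector.

The character $[L_{\tau Z}]$ has order $\lambda(Z)+h$ and occurs in $\rho_{\tau Z}$. By (6.4), it occurs in $\varphi\rho_Z$, among the terms of lowest order. By (2.5) and (6.1), all such terms have the form $[L_{\tau'Z'}]$ with $Z'\le Z$. So $\tau Z=\tau'Z'$ for some $Z'\le Z$.

If $Z'<Z$, the induction hypothesis gives $\tau Z=\tau Z'$, contradicting injectivity. Hence $\tau Z=\tau'Z$.

This proves the assertions about $L_Z\circ L$ in (1) and (2). The assertions about $L\circ L_Z$ follow from the same argument with the order of the factors reversed. One uses the derivation $g\mapsto\varphi^{-1}(g\triangleright\varphi)$, Proposition 5.1 for the pair $(X,M)$, and extensions with submodule $M$.

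Finally, (1) and (2.2) give
$$\tfrac12\big(\Lambda(L,L_Z)+\Lambda(L_Z,L)\big)=\operatorname{ext}^1(M,Z).$$
This proves (3). ∎
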